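\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bF}{{\bf F}}
\newcommand{\bu}{{\bf u}}

\begin{document}

\title{Functional determinants and real potentials\\ with few resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compactly supported potential in three dimensions has $N(r)=O(r^3)$
scattering resonances of modulus at most $r$, and a lower bound of the same
order has long been expected for every non-zero real potential. We show that
this lower bound is false. For a Baire generic smooth real potential supported
in a given ball, $N(r)/r^3$ has lower limit zero. Its upper limit is positive,
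so there is no Weyl law either. The proof reduces the Fredholm determinant to a
finite determinant of boundary data. A very weak oscillating layer gives the
boundary matrix an almost exact zero mode throughout a large region of complex
frequencies. The factor belonging to this mode is then chosen, by contour
integration, so that it cancels nearly all of the other zeros.
\end{abstract}

\newpage

\section{Introduction}
\label{intro}

The subject of this paper is the number of scattering resonances of
$-\Delta+V$ on $\mathbb R^3$, where $V$ is real and compactly supported.
Resonances are the zeros of a functional determinant, and our approach to them
has some resemblance to the treatment of Sturm-Liouville systems by Kirsten and
McKane~\cite{km}. Those authors encode the spectrum in a finite determinant of
boundary data. They express this determinant through one distinguished
solution, divide out the zero mode, and finish by contour integration. Here
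we begin with a distinguished solution and build a
potential for which it is almost a zero mode. Contour integrals then tell us how
to adjust the potential so that its determinant has few zeros.

Let $N_V(r)$ count the resonances of modulus at most $r$; general references
are \cite{dz,zw17}. In one dimension $N_V(r)/r$ tends to a positive limit
whenever $V\neq0$~\cite{zw87}. In three dimensions Zworski proved that
$N_V(r)=O(r^3)$~\cite{zw89a}, and that $N_V(r)/r^3$ has a positive limit for
radial potentials with a jump at the edge of their support~\cite{zw89b,ste}.
General lower bounds are far weaker. There are infinitely many
resonances~\cite{sz}, and $\limsup N_V(r)/r>0$ if $V$ is smooth~\cite{sab}.
Under sign conditions on $V$ there are at least $cr^2$ on the imaginary
axis~\cite{lp,vas}. Complex potentials may have none at all~\cite{chr}. The
natural conjecture is that every real $V\neq0$ satisfies
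\beq
N_V(r)\geq c\,r^3\quad\mbox{for some $c>0$ and all large $r$}.
\label{conj}
\eeq
For the problems of an optimal lower bound and of an asymptotic formula, see
\cite[Section 2]{zw17} and \cite{dv}. The results on generic potentials have
all pointed towards (\ref{conj}). Generically the order of growth is
three~\cite{ch}, and the optimal upper bound is attained as an upper
limit~\cite{cun}. In suitable analytic families the asymptotic formula holds
outside a pluripolar set~\cite{dv}.

We will show that (\ref{conj}) is nevertheless false. Let $\cV$ be the
Fr\'echet space of real $C^\infty$ functions supported in a ball $|x|\le R_0$.
We prove that, for all $V$ in a dense $G_\delta$ subset of $\cV$,
\beq
\liminf_{r\to\infty}\frac{N_V(r)}{r^3}=0,\qquad
\limsup_{r\to\infty}\frac{N_V(r)}{r^3}\geq\frac{R_0^3}{3}.
\label{main}
\eeq
The first statement is the new one. The second is of the kind found in
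\cite{ch,cun}. We include it because it costs nothing extra, and shows that
$N_V(r)/r^3$ has no limit. Several of our tools are borrowed. The second order
effect of an oscillating potential is familiar from
homogenisation~\cite{dvw,dro}, and superposing oscillations to produce a
prescribed quadratic effect goes back to Nash~\cite{nash}. Moving many zeros
through a single channel is the pole placement of control theory~\cite{won}.
We also use a variant of the Wegner and Minami estimates~\cite{weg,min}, and an
elementary form of the approximation of subharmonic functions by logarithms of
analytic ones~\cite{yul}.

The paper is arranged as follows. In Section \ref{boundary} we reduce
(\ref{main}) to an estimate for a finite determinant at one frequency scale.
The layer and its zero mode are constructed in Section \ref{layer}. In Section
\ref{extracted} we locate the zeros of the determinant with that mode
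extracted, and in Section \ref{cancel} we cancel most of them. Section
\ref{conclusion} contains a summary and some open questions. Three technical
matters are left to appendices: asymptotic estimates in Appendix \ref{appA},
the effect of an oscillating potential in Appendix \ref{appB}, and the
splitting of multiple zeros in Appendix \ref{appC}.

\section{The boundary determinant}
\label{boundary}

We write the energy as $-\sigma^2$, so that $\Re\sigma>0$ is the physical
half-plane. Let $G_\sigma$ have kernel $e^{-\sigma|x-y|}/4\pi|x-y|$, and put
\[
\cD(\sigma)={\det}_2(I+VG_\sigma),
\]
the operators acting on $L^2$ of a ball which contains the support of $V$. This
function is entire and depends continuously on $V$. Its non-zero zeros are the
resonances, with their multiplicities and with the eigenvalues
included~\cite{dz,ik}. We take $N_V(r)$ to be the number of zeros in
$|\sigma|\le r$. Other conventions change it by a bounded amount.

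Fix $\theta=1/100$. We call $V_0$ \emph{admissible} if it is a real polynomial
times a real radial cut-off function, is supported in $|x|\le1-b$ for some
$0<b<1/4$, and satisfies
\beq
|\widehat{V_0}(\zeta)|\le C\exp\big(|\Im\zeta|-|\Re\zeta|^{1-\theta/2}\big),
\qquad\zeta\in\mathbb C^3.
\label{gevrey}
\eeq
The last condition holds if the cut-off is in a Gevrey class of index close
enough to one. Let $V_0$ be admissible and $0<\delta<1/10$. Our aim is to
construct, for all large $r$, real smooth potentials $W_r^\pm$ which are
supported in $|x|\le1+1/r$, tend to zero in $C^\infty$ as $r\to\infty$, and
satisfy
\beq
N_{V_0+W_r^-}(r/2)\le C_*\delta r^3,\qquad N_{V_0+W_r^+}(r)\geq0.4\,r^3,
\label{onescale}
\eeq
where $C_*$ is an absolute constant.

This is enough to give (\ref{main}). For each positive integer $j$, consider the
set of $V\in\cV$ with $N_V(r)<r^3/j$ for some $r>j$, and the set with
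$N_V(r)>R_0^3r^3/3$ for some $r>j$. Both are open by Rouch\'e's theorem, since
$r$ may be increased slightly so that the circle carries no zero. Polynomials
times radial Gevrey cut-offs supported in $|x|<R_0$ are dense in $\cV$. Such a
$V$ becomes admissible under the scaling $R_1^2V(R_1x)$, if $R_1<R_0$ is close
enough to $R_0$, and this scaling multiplies the resonances by $R_1$. So both
sets are dense by (\ref{onescale}), and Baire's theorem applies.

From now on $V_0$ and $\delta$ are fixed and $r$ is large. We put
\[
h=r^{1-\theta},\qquad t=e^{-2h},\qquad d=\lfloor r^{2/3}\rfloor .
\]
The positive constants $c$ and $C$ may depend on $V_0$ and $\delta$, but not on
$r$. The pairing $\langle u,v\rangle=\int uv$ involves no complex conjugation.
A dot denotes $d/d\sigma$, and a holomorphic function of $\sigma$ is called
\emph{real} if it commutes with conjugation.

Let $Y_i$ be a real orthonormal basis of spherical harmonics, $Y_i$ having
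degree $\ell=\ell_i$. We refer to $i$ as a channel. With $\rho=|x|$ and
$f_\ell(z)=(\pi z/2)^{1/2}I_{\ell+1/2}(z)$, define
\[
\phi_i(x)=\frac{f_\ell(\sigma\rho)}{\rho f_\ell(\sigma)}\,Y_i(x/\rho),\qquad
E_\ell=\frac{2(-1)^\ell}{\sigma}f_\ell(\sigma)^2 .
\]
Thus $\phi_i$ solves $\Delta\phi_i=\sigma^2\phi_i$ and equals $Y_i$ on the unit
sphere. The addition theorem reads
\[
G_{-\sigma}-G_\sigma=\sum_iE_{\ell_i}\,\phi_i\otimes\phi_i .
\]
We only need $\Re\sigma\ge0$ and $cr\le|\sigma|\le Cr$. If $L$ is a large
enough multiple of $r$, the power series of $f_\ell$ shows that the part $Z$ of
this sum with $\ell_i>L$ has trace norm at most $e^{-2r}$ on $|x|\le2$. On the
same ball $\|G_\sigma\|\le C/r$~\cite[Theorem 1]{zw17}, so
$\cT_V=(I+VG_\sigma)^{-1}V$ is uniformly bounded. The multiplication rule for
$\det_2$ gives
\begin{align}
\cD(-\sigma)&=\cD(\sigma)\,e^{-\sigma\int V/2\pi}
\det\big(I+\cT_V(G_{-\sigma}-G_\sigma)\big)\nonumber\\
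&=\cD(\sigma)\,e^{-\sigma\int V/2\pi}\det(I+\cT_VZ)\,\det(EM).
\label{factor}
\end{align}
In the second line $\Re\sigma>0$, $E$ is the diagonal matrix with entries
$E_{\ell_i}$, and
\beq
M_{ij}=E_{\ell_i}^{-1}\delta_{ij}+
\big\langle\phi_i,(I+\cT_VZ)^{-1}\cT_V\phi_j\big\rangle,\qquad\ell_i,\ell_j\le L.
\label{M}
\eeq
This is the boundary matrix. It has $O(r^2)$ rows, it is holomorphic and
symmetric, and it is real when $V$ is real.

The layer will contribute roughly $t$ to each diagonal entry of $M$. To see how
large this makes the determinant, put $\nu=\ell+1/2$ and
\[
\kappa=(\sigma^2+\nu^2)^{1/2},\qquad
\varphi(\nu,\sigma)=\Re\big[\kappa-\nu\,{\rm arsinh}(\nu/\sigma)\big],
\]
with $\Re\kappa>0$. Up to powers of $r$ we have $|E_\ell|=e^{2\varphi}$ (see
Appendix \ref{appA}). So we expect $\ln|\det(EM)|$ to be close to
\beq
U(\sigma)=\int_0^\infty4\nu\,\big(\varphi(\nu,\sigma)-h\big)_+\,d\nu .
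\label{U}
\eeq
For $h=0$ this is the function which governs the radial
case~\cite{zw89b,ste}.

We need a few properties of $U$. First, $\varphi$ is harmonic in $\sigma$,
increases along rays from the origin, and $\varphi(0,\sigma)=\Re\sigma$.
Secondly, with $z=\nu/\sigma$, the quantity
$\beta=-\partial_\nu\varphi=\Re\,{\rm arsinh}\,z$ satisfies
\beq
\Re z\le\sinh\beta\le|z|\le\cosh\beta,\qquad
\beta\le2\Re z\ \mbox{ if }|z|\le1/2 .
\label{beta}
\eeq
So for $\Re\sigma>h$ the equation $\varphi=h$ has a single root $\nu_*$, and
$\nu_*\le3|\sigma|$. It follows that $U\le18|\sigma|^2\Re\sigma$ and
$|\nabla U|\le C|\sigma|^2$. Differentiating (\ref{U}) twice gives
$\Delta U=4\nu|\kappa|^2/(|\sigma|^2\beta)$, evaluated at $\nu=\nu_*$. Since
$|\kappa|^2\geq|\sigma|\Re\sigma$, we obtain from (\ref{beta})
\beq
4\Re\sigma\le\Delta U\le C|\sigma|^2/\Re\sigma\qquad(\Re\sigma>h).
\label{lapU}
\eeq

We next choose the amount by which the determinant is to be reduced. Let
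$\tilde U$ be the part of the integral (\ref{U}) with $\nu\geq\delta r$. It is
of class $C^{1,1}$, and $\Delta\tilde U=\Delta U$ where $\tilde U>0$. Put
\[
\Phi(\sigma)=\gamma\big(\ln(|\sigma|/r)\big)\,\tilde U(\sigma).
\]
Here $\gamma$ is smooth and non-increasing with $\gamma''\le\delta/9$. It equals
$1-\delta$ for $|\sigma|\le2r$ and vanishes for $|\sigma|\geq Rr$, where $R$
depends on $\delta$. The term of $\Delta\Phi$ containing $\gamma'$ is not
positive, and the one containing $\gamma''$ is at most $2\delta\Re\sigma$. Hence
\beq
\Delta\Phi\le(1-\delta/2)\Delta U,\qquad|\Delta\Phi|\le Cr^{1+\theta},\qquad
U-\Phi\le150\,\delta r^3\ \mbox{ for }|\sigma|\le2r .
\label{Phi}
\eeq
On the support of $\Phi$ we have $\delta r/3\le|\sigma|\le Rr$. By the first
inequality of (\ref{beta}) we also have $\Re\sigma\geq(1+c_0)h$ there, for some
$0<c_0<1/2$.

We will find $W_r^-$, and a radius $r'\in[r,r+1]$, such that
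\beq
\ln|\det(EM)|\le U-\Phi+o(r^3)\qquad\mbox{for }|\sigma|=r',\ \Re\sigma\geq2h .
\label{goal}
\eeq
On the short arcs $0\le\Re\sigma\le2h$, the operator in the first line of
(\ref{factor}) differs from $I+\cT_VZ$ by one of rank $O(r^2)$ and norm
$O(e^{8h})$. Its determinant is therefore at most $\exp(Cr^2h)$. For
$\Re\sigma\ge0$ the Hilbert-Schmidt norm of $VG_\sigma$ is bounded, and so is
$\cD$. Thus (\ref{goal}) implies $\ln|\cD|\le151\,\delta r^3$ on the whole circle
$|\sigma|=r'$. Moreover $|\cD|\geq1/2$ at a fixed large positive value of
$\sigma$. Jensen's formula then gives the first inequality of (\ref{onescale}).

\section{A layer with a zero mode}
\label{layer}

We start by fixing the region in which the zero mode will exist. Let $\Omega_*$
be a bounded Jordan domain with smooth boundary, symmetric about the real axis,
such that
\[
\{\Re z>0,\ \delta/4\le|z|\le R+1\}\subset\Omega_*\subset\{\Re z>0,\ |z|>\delta/8\}.
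\]
Put $\Omega_2=(1+c_0/2)h+r\Omega_*$. The support of $\Phi$ lies in $\Omega_2$,
at distance at least $c_0h/2$ from the boundary. Let $\cG$ be the Green function
of the exterior of $\Omega_2$ with pole at infinity, extended by zero. Near
$\Omega_2$ it is comparable to ${\rm dist}(\sigma,\Omega_2)/r$. Define
\[
\Omega_0=\{\cG<3c_1r^{-\theta}\},\qquad\Omega_1=\{\cG<c_2r^{-\theta}\},
\]
where $c_2\in[c_1,2c_1]$ will be chosen in Section \ref{cancel}. If $c_1$ is
small, a neighbourhood of $\Omega_0$ of width $ch$ lies in
\[
\cR=\{\Re\sigma>(1+c_0/8)h,\ \ \delta r/10<|\sigma|<Cr\}.
\]

The $K=2d+1$ channels of degree $d$ will be called \emph{soft}, and labelled
$0,\ldots,K-1$. The others will be called \emph{hard}. The operator
$\Lambda=-\Delta_{S^2}-d(d+1)$ has eigenvalues
$\Lambda_\ell=\ell(\ell+1)-d(d+1)$, so it annihilates precisely the soft
channels. Matrices are measured using the positive diagonal matrix $n(\sigma)$:
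\[
n_i^2=|E_{\ell_i}|^{-1}+t\max(1,|\Lambda_{\ell_i}|),\qquad\hat X=n^{-1}Xn^{-1}.
\]
The $\ln n_i$ are $O(r)$ and have bounded gradients. Let $T_0$ be the matrix
$\langle\phi_i,\cT_{V_0}\phi_j\rangle$. It is shown in Appendix \ref{appA} that,
on $\cR$,
\beq
\|\hat T_0\|\le C/r,\qquad
\mbox{the soft columns of $E^{-1}+T_0$ are $O(te^{-ch})$}.
\label{old}
\eeq

Although a potential is only a multiplication operator, a rapidly oscillating
one can imitate a differential operator of high order. By a \emph{boundary form}
we mean an expression
\[
Q(u,v)=\sum_{|\alpha|+|\alpha'|\le5d}\int_{S^2}q_{\alpha\alpha'}
\big(\partial^\alpha u\,\partial^{\alpha'}v+\partial^\alpha v\,\partial^{\alpha'}u\big),
\]
where the $q_{\alpha\alpha'}$ are complex polynomials of degree at most $3L$.
Let $\|Q\|=\max\sup_{S^2}|q_{\alpha\alpha'}|$, and let $[Q]$ be the matrix
$Q(\phi_i,\phi_j)$. Then $\|[Q]\|\le r^{O(d)}\|Q\|$. In this and similar factors
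the constant implied in $O(d)$ is absolute. We fix an integer $B\geq1000$ and
put
\[
A=6B+10,\qquad\eta=r^{-30Ad}.
\]
We take $B$ so large that the finitely many factors $r^{O(d)}$ occurring below
are at most $\eta^{-1/10}$. Note that $e^{-ch}$ is smaller than any fixed power
of $\eta$.

In Appendix \ref{appB} we construct potentials $W_Q$, for $\|Q\|\le\eta$, with
the following properties.
\begin{itemize}
\item[(i)] $W_Q$ depends polynomially on $Q$, and is real if $Q$ is real. It is
supported in $1-b/2\le|x|\le1+r^{-2}$, and tends to zero in $C^\infty$ as
$r\to\infty$, uniformly in $Q$.
\item[(ii)] On $\cR$ the boundary matrix of $V_0+W_Q$ is
\beq
M=E^{-1}+T_0+t\Theta+t[Q]+O(t\eta^B).
\label{synth}
\eeq
Here $\Theta(\sigma)$ is diagonal, holomorphic, real and independent of $Q$. Its
entries are $\Theta_\ell=-\Lambda_\ell(1+o(1))$, and in particular $\Theta_d=0$.
\end{itemize}

Boundary forms give us control of the soft columns. For soft $k$ let
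${\cal Y}_k=\rho^dY_k$ be the corresponding harmonic polynomial. Define operators
on the sphere, and in the radial direction, by
\begin{align*}
{\cal L}_kf&=\frac{4\pi}{(2d+1)!!}\,{\cal Y}_k(\partial)\big(\rho^df(x/\rho)\big)\Big|_{\rho=1},\\
{\cal A}_jv&=2\,\partial_\rho^j\Big(\partial_\rho+\frac1\rho\Big)\cdots
\Big(\partial_\rho+\frac d\rho\Big)(\rho v)\Big|_{\rho=1}.
\end{align*}
For soft $k'$ the function ${\cal L}_kY_{k'}$ is the constant $\delta_{kk'}$. By
rotational covariance it follows that $\int{\cal L}_kf=4\pi\int Y_kf$ for every
$f$. The recurrence $f_\ell'+\ell f_\ell/z=f_{\ell-1}$, with $f_0=\sinh$, gives
\[
{\cal A}_j\phi_{k'}=\mu\,\sigma^j\big(1-(-1)^je^{-2\sigma}\big)Y_{k'},\qquad
\mu=\frac{\sigma^de^\sigma}{f_d(\sigma)},\qquad1\le|\mu|\le r^{2d}.
\]
Now let $j\le2d$, and consider
\[
\frac1{\Lambda_{\ell_i}}\int_{S^2}Y_i\,(\Lambda u)({\cal L}_k{\cal A}_jv)\quad(i\mbox{ hard}),\qquad
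\frac1{4\pi}\int_{S^2}({\cal L}_iu)({\cal L}_k{\cal A}_jv)\quad(i\mbox{ soft}).
\]
If either argument is a soft $\phi_{k'}$, these expressions vanish unless
$(u,v)=(\phi_i,\phi_k)$. For that pair they equal
$\mu\sigma^j(1+O(e^{-2h}))$. We symmetrise them and take linear combinations. In
this way every symmetric matrix polynomial $X(\sigma)$ of degree at most $2d$
gives a boundary form $Q_X$, linear in $X$ and real when $X$ is, such that
\beq
\|Q_X\|\le r^{O(d)}\|X\|,\qquad
[Q_X]=\mu X+O(e^{-h}\|X\|)\ \mbox{ in the soft columns}.
\label{columns}
\eeq
Norms of polynomials are always supremum norms over $\Omega_0$.

The degree $2d$ is much too small for our purposes. We increase it by spreading
the zero mode over all $K$ soft channels. Map the exterior of the unit disc
conformally onto the exterior of $\Omega_2$, respecting the symmetry, and let
$P$ be a real polynomial whose zeros are the images of the $d$th roots of unity.
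These are the Fej\'er points~\cite{wal}. Since the boundary is smooth, comparison
of a Riemann sum with its integral shows that $P$ can be normalised so that
\[
c\le|P|\,e^{-d(\cG-3c_1r^{-\theta})}\le C ,
\]
the upper bound holding everywhere and the lower bound where $\cG\geq1/d$. In
particular $|P|$ is comparable to one on $\partial\Omega_0$. A holomorphic
function $g$ may be expanded in powers of $P$:
\[
\Pi_mg=\sum_{j<m}g^{[j]}P^j,\qquad
g^{[j]}(\sigma)=\frac1{2\pi i}\oint\frac{P(z)-P(\sigma)}{z-\sigma}\,
\frac{g(z)\,dz}{P(z)^{j+1}},
\]
where the contour surrounds the zeros of $P$. Each $g^{[j]}$ is a polynomial of
degree less than $d$, and $\Pi_m$ is a projection onto the polynomials of degree
less than $md$. For $j<K$ we have $\|g^{[j]}\|\le C^d\sup_{\Omega_0}|g|$. Summing
the geometric series gives Hermite's formula
\[
g(\sigma)-\Pi_mg(\sigma)=\frac1{2\pi i}\oint\frac{P(\sigma)^m}{P(z)^m}\,\frac{g(z)\,dz}{z-\sigma}.
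\]
Therefore, for $i=0,1$,
\beq
\sup_{\Omega_{i+1}}|g-\Pi_mg|\le e^{-cmdr^{-\theta}}\sup_{\Omega_i}|g|,\qquad
\|\Pi_mg\|\le e^{Cmd}\sup_{\Omega_1}|g| .
\label{hermite}
\eeq

Let ${\bf e}_i$ be the unit vector of channel $i$. Our zero mode will be
\[
\bF(\sigma)=\sum_{j=0}^{K-1}P(\sigma)^j{\bf e}_j .
\]
Every vector polynomial $\ba$ of degree less than $Kd$ can be written as $X\bF$,
with $X$ symmetric and of degree less than $2d$. By the expansion above, it is
enough to obtain each $P^j{\bf e}_i$, $j<K$, from a symmetric matrix of degree at
most one in $P$. Let $S_{ij}={\bf e}_i{\bf e}_j^T+{\bf e}_j{\bf e}_i^T$. If $i$ is
hard, $S_{ij}\bF=P^j{\bf e}_i$. If $i$ is soft, we use
\[
S_{ij}\bF=P^j{\bf e}_i+P^i{\bf e}_j,\qquad
(S_{ij}-PS_{i-1,j})\bF=P^j{\bf e}_i-P^{j+1}{\bf e}_{i-1}.
\]
For a fixed value of $i+j$ we thus have all differences of the vectors in
question, and the sum of two of them, and so each one separately. This defines a
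linear map $X(\ba)$, which preserves reality and has norm at most $C^d$.

Two fixed forms are needed as well. Let $J$ be the $(K-1)\times K$ matrix acting
on the soft channels by $(Jv)_j=v_j-Pv_{j-1}$, so that $J\bF=0$. Let $Q_0$ be the
form (\ref{columns}) belonging to $X=\eta^2J^TJ$. Its role is to prevent there
being any soft zero mode other than $\bF$. The second form $Q_1$ is found in
Appendix \ref{appC}. It is real, $\|Q_1\|\le\eta^{3/2}$, and $[Q_1]$ has vanishing
soft columns. Furthermore, the hard block $M_*$ of
$E^{-1}+T_0+t\Theta+t[Q_0+Q_1]$ satisfies
\beq
|\hat M_*v|+\big|v^T\hat{\dot M}_*v\big|\geq\eta^{450}
\qquad\mbox{for all $\sigma\in\Omega_0$ and all unit vectors $v$}.
\label{nd}
\eeq

We now take $Q=Q_0+Q_1+Q_{X(\ba)}$, with $\|\ba\|\le\eta^{B/2}$. Equations
(\ref{old}), (\ref{synth}) and (\ref{columns}) give
\[
M\bF=t\mu\big(\ba+{\bf R}(\ba)\big),\qquad\sup_{\Omega_0}|{\bf R}(\ba)|\le\eta^{B-1},
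\]
where ${\bf R}$ is holomorphic in $\ba$ and $\sigma$. By Cauchy's inequality,
$\Pi_K{\bf R}$ is a contraction on the ball of half the radius. So for every
vector polynomial $\bc$ of degree less than $Kd$ with $\|\bc\|\le\eta^B$, the
equation $\ba+\Pi_K{\bf R}(\ba)=\bc$ has a unique solution in that ball. It is
holomorphic in $\bc$, and real when $\bc$ is real. We regard $M$ as a function of
$\bc$ from now on. Since $Kdr^{-\theta}$ is of order $r^{4/3-\theta}$, we find
from (\ref{hermite}) that
\beq
M\bF=t\mu\,\bc+O\big(e^{-r^{1.3}}\big)\qquad\mbox{on }\overline\Omega_1 .
\label{zeromode}
\eeq
For $\bc=0$, therefore, $\bF$ is a zero mode with an error far smaller than any
$e^{-Cr}$. The polynomial $\bc$ remains at our disposal.

\section{The determinant with the zero mode extracted}
\label{extracted}

A prime will indicate that channel $0$ has been deleted from a matrix or a
vector. Since $\bF$ has component $1$ in that channel, replacing ${\bf e}_0$ by
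$\bF$ is a change of basis of determinant one. Hence
\beq
\det M=g\,\det M',\qquad g=\bF^TM\bF-{\bf y}^T(M')^{-1}{\bf y},\qquad{\bf y}=(M\bF)' .
\label{schur}
\eeq
In this section we study $\det M'$. Throughout, $\sigma$ lies in $\Omega_0$ at
distance at least $10$ from the boundary, and the estimates are uniform in $\bc$.
By construction
\beq
M'=\begin{pmatrix}t\mu\eta^2J'^TJ'&0\\0&M_*\end{pmatrix}+O(t\eta^{499}).
\label{blocks}
\eeq
The square matrix $J'$ is triangular with unit diagonal, and its inverse has norm
at most $C^d$. So the normalised soft block is bounded below by $\eta^3$. The
matrix $\hat M'$ is bounded, and by Cauchy's inequality so are the normalised
derivatives of $M'$. We need two kinds of information about the zeros $\sigma_j$
of $\det M'$.

\begin{itemize}
\item[(i)] \emph{The zeros are simple and separated.} Put $s=\eta^{460}$. By
(\ref{blocks}), the inequality (\ref{nd}) holds for $M'$ with $s$ on the right.
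To see this, treat separately the cases in which the soft part of $v$ is larger
or smaller than $\eta^{452}$. Every complex plane contains a unit vector on which
a given quadratic form vanishes. So the second smallest singular value of
$\hat M'$ is at least $s$.

Suppose that the smallest singular value at a point $\sigma_*$ is $s_1\le s^5$.
Freeze $n$ at $\sigma_*$, and diagonalise $\hat M'(\sigma_*)$ by a unitary
congruence (Takagi's factorisation). Let $v$ be the basis vector belonging to
$s_1$. For $|\sigma-\sigma_*|\le s^3$ the block complementary to $v$ is
invertible, and its Schur complement is
\[
s_1+\big(v^T\hat{\dot M}{}'v\big)(\sigma-\sigma_*)+O(|\sigma-\sigma_*|^2/s).
\]
The linear coefficient has modulus at least $s/2$. By Rouch\'e's theorem there is
exactly one zero in this disc, and it lies within $4s_1/s$ of $\sigma_*$.

We conclude that the $\sigma_j$ are simple, and
\beq
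|\sigma_i-\sigma_j|\geq s^3\geq e^{-Cd\ln r}\ \ (i\ne j),\qquad
\|(M')^{-1}\|\le\frac{e^{Cr}}{\min(1,\min_j|\sigma-\sigma_j|)}.
\label{simple}
\eeq
The null vector $\bu_j$ of $M'(\sigma_j)$ can be normalised by
$\bu_j^T\dot M'(\sigma_j)\bu_j=1$, and then $|\bu_j|\le e^{Cr}$. Since $M'$ is
symmetric, the residue of $(M')^{-1}$ at $\sigma_j$ is $\bu_j\bu_j^T$. The same
reduction shows that, for $\|\bc\|\le e^{-r^{1.2}}$, both $\sigma_j$ and $\bu_j$
are Lipschitz functions of $\bc$ with constant $e^{Cr}$.

\item[(ii)] \emph{The zeros have density $\Delta U/2\pi$.} By (\ref{Ebounds}),
\[
\ln(|E_{\ell_i}|n_i^2)=2(\varphi-h)_++O(\ln r).
\]
Summing over the channels gives $U+O(r^2\ln r)$. As $\hat M'$ is bounded, it
follows that
\beq
\ln|\det(E'M')|\le U+Cr^2\ln r .
\label{upper}
\eeq
We claim that the opposite inequality, with $-Cr^2\ln r$, holds somewhere in
every unit disc. For a hard channel put $Z_\ell=tE_\ell\Theta_\ell$. By
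(\ref{Ebounds}), $\dot Z_\ell/Z_\ell=2\kappa/\sigma+O(1/h)$. This has modulus
between $cr^{-\theta/2}$ and $C$, and varies by a factor $1+o(1)$ over the disc.
So the part of the disc where $|1+Z_\ell|\le r^{-2/3}(1+|Z_\ell|)$ has area
$O(r^{\theta-4/3})$. There are $O(r)$ values of $\ell$, so some point avoids all
these sets. At that point the hard entries of $E^{-1}+t\Theta$ have normalised
size at least $cr^{-2/3}$, while the rest of $\hat M_*$ has norm $O(1/r)$.
Together with (\ref{blocks}) this proves the claim.

The function $\ln|\det(E'M')|$ is subharmonic, and $U$ varies by $O(r^2)$ over a
disc of radius two. The mean value inequality at the point just found shows that
the difference of the two functions has $L^1$ norm $O(r^2\ln r)$ on every unit
disc. We integrate this difference against the Laplacian of a cut-off function.
A cut-off on the unit scale gives
\beq
\#\{\sigma_j\mbox{ in a unit disc}\}\le Cr^2\ln r .
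\label{unit}
\eeq
For an open square $S$ of side $d$, take a cut-off supported in $S$ and equal to
one outside a margin of width $r^{1/2}$. The total error is
$O(dr^{3/2+\theta})$, whereas $\int_S\Delta U\geq4hd^2$ by (\ref{lapU}). Therefore
\beq
\#\{\sigma_j\in S\}\geq\frac{1-o(1)}{2\pi}\int_S\Delta U .
\label{square}
\eeq
\end{itemize}

\section{Cancellation of the zeros}
\label{cancel}

According to (\ref{schur}), a zero of $\det M'$ ceases to be a zero of $\det M$ if
$g$ has a pole there. This alone achieves nothing, since $g$ will normally have a
zero close to each pole. We first find residues which make $g$ as small as
$e^{-\Phi}$. We then show that a real choice of $\bc$ produces them.

For $j=1,\ldots,9$ let $O_j$ be the set of points of $\Omega_2$ whose distance
from $\partial\Omega_2$ exceeds $jc_0h/20$. Suppose that $\Psi\geq0$ is of class
$C^{1,1}$, is symmetric about the real axis, and is supported in $O_j$ at
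distance at least $ch$ from $\partial O_j$. Suppose also that
\[
\Delta\Psi\le(1-\delta/2)\Delta U,\qquad|\Delta\Psi|\le m .
\]
We approximate $\Psi$ by $\ln|p/q|$, where $p$ and $q$ are real monic polynomials.

Tile the half-plane $\Im\sigma>0$ by squares $S$ of side $d$. In each, select
$\lfloor\int_S(\Delta\Psi)_+/2\pi\rfloor$ of the zeros of $\det M'$, which is
possible by (\ref{square}). We do this by listing the zeros so that those in a
common unit square are consecutive, and taking evenly spaced members of the list.
The proportion selected is at most $Cm/h$. So by (\ref{unit}), a unit disc
contains $O(1+mr^{1+\theta}\ln r)$ selected zeros. These zeros and their
conjugates are the zeros of $p$. Let $q$ have a zero of order
$\lfloor\int_S(\Delta\Psi)_-/2\pi\rfloor$ at the centre of $S$ and at the conjugate
point. Since $\int\Delta\Psi=0$ and only $O(r^{2/3})$ squares are involved, we can
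ensure that $\deg q\le\deg p$ by deleting $O(r^{2/3})$ conjugate pairs of zeros of
$q$.

Now compare $\ln|p/q|$ with
$\Psi(\sigma)=(2\pi)^{-1}\int\ln|\sigma-z|\,\Delta\Psi(z)$. There are four sources
of error. Moving the masses within the squares not adjacent to $\sigma$ costs
$O(mdr)$. Rounding and deletion cost $O(r^{2/3}\ln r)$. The adjacent squares cost
$O(md^2\ln r)$, apart from the zeros within unit distance of $\sigma$. Among these
last, the zeros of $q$ only increase $|p/q|$, and by (\ref{simple}) each zero of
$p$ other than the nearest costs $O(d\ln r)$. The total is less than
\[
\cE=r^{2/3+2\theta}(1+mr).
\]
So, if $\omega(\sigma)$ denotes the smaller of $1$ and the distance to the zeros of
$p$,
\[
|p/q|\le e^{\cE}\ \mbox{ on }\partial O_j,\qquad
\omega\,|q/p|\le e^{\cE-\Psi}\ \mbox{ in }O_j .
\]

Given a function $g_j$ which is holomorphic near $\overline O_j$, we define in $O_j$
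\beq
g_{j+1}(\sigma)=\frac{q(\sigma)}{p(\sigma)}\,\frac1{2\pi i}
\oint_{\partial O_j}\frac{p(z)}{q(z)}\,\frac{g_j(z)\,dz}{z-\sigma}.
\label{contour}
\eeq
The integral equals $g_jp/q$ minus its principal parts. So $g_{j+1}-g_j$ is a
polynomial of degree less than $\deg q$, divided by $p$. It is therefore a sum of
simple fractions with poles at the zeros of $p$. At distance at least $ch$ from the
contour we have
\beq
\omega\,|g_{j+1}|\le e^{3\cE-\Psi}\sup_{O_j}|g_j| .
\label{step}
\eeq
In particular the residues are at most $e^{3\cE}\sup|g_j|$.

We cannot take $\Psi=\Phi$ at once, because the factor $e^{3\cE}$ would be far too
large. Instead we use (\ref{contour}) nine times. For $j\le8$ let
$m_j=r^{(j-5)/4}$. Choose $\Psi_j$ with $|\Delta\Psi_j|\le m_j$ which equals
$cm_jh^2$ on a neighbourhood of $O_{j+1}$ of width $ch$. This is allowed because
$m_j\le h$, and it makes $g_{j+1}$ holomorphic near $\overline O_{j+1}$. For $j=9$
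take $\Psi_9=\Phi$ and $m_9=Cr^{1+\theta}$, as permitted by (\ref{Phi}). For $j\le8$
we have
\[
\cE_j+\cE_{j+1}\le Cm_jr^{23/12+3\theta}=o(m_jh^2),
\]
so each step gains more than the next one loses. By (\ref{step}),
$\sup_{O_j}|g_j|\le e^{-3\cE_j}\sup|g_1|$ for $2\le j\le9$. Also $3\cE_1<r/2$.

The outcome is a family of linear functionals $w_j$, one for each zero $\sigma_j$,
on the bounded holomorphic functions $g_1$ on $\Omega_2$. They satisfy
\beq
|w_j(g_1)|\le e^r\sup_{\Omega_2}|g_1|,\qquad
\Big|g_1(\sigma)+\sum_j\frac{w_j(g_1)}{\sigma-\sigma_j}\Big|\le
r^5e^{-\Phi(\sigma)}\sup_{\Omega_2}|g_1| ,
\label{residues}
\eeq
the second inequality holding when $r\le|\sigma|\le2r$, $\Re\sigma\geq2h$ and
$\sigma$ is at distance at least $r^{-5}$ from the zeros. We have $w_j=0$ if
$\sigma_j$ is real or lies outside $\Omega_2$. For real $g_1$, conjugate zeros carry
conjugate values of $w_j$. We make the selection of zeros at $\bc=0$. For the real
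$\bc$ used below the zeros move by much less than their separation, so the same
selection serves and the $w_j$ depend continuously on $\bc$.

It remains to choose $\bc$. By (\ref{unit}) there are $O(r^4\ln r)$ zeros. So we can
fix $c_2$ in such a way that, at $\bc=0$, no zero lies within $r^{-5}$ of
$\partial\Omega_1$. From now on $j\geq1$ labels the zeros in $\Omega_1$. Then
(\ref{schur}) gives
\beq
g=g_0-\sum_j\frac{z_j^2}{\sigma-\sigma_j},\qquad z_j=\bu_j^T{\bf y}(\sigma_j),
\label{partial}
\eeq
with $g_0$ holomorphic in $\Omega_1$. Using the data at $\bc=0$, define vectors
${\bf x}_j(\sigma)$ by
\[
{\bf x}_j'=\frac{M'(\sigma)\bu_j}{t\mu\,(\sigma-\sigma_j)},\qquad\bF^T{\bf x}_j=0 .
\]
They are holomorphic and $O(e^{Cr})$ on $\Omega_0$. By the symmetry of $M'$ and the
normalisation of $\bu_j$, the value of $t\mu\,\bu_i^T{\bf x}_j'$ at $\sigma_i$ is
$\delta_{ij}$. Put $K_1=\lfloor r^{1/2}\rfloor$ and $\varrho=\exp(-r^{5/4})$, and take
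\[
\bc=\zeta_0{\bf e}_0+\sum_j\zeta_j\,\Pi_K{\bf x}_j,\qquad
\|\zeta_0\|\le\varrho,\quad|\zeta_j|\le\varrho .
\]
Here $\zeta_0$ is a real polynomial of degree less than $K_1d$, and the $\zeta_j$ are
numbers. At conjugate zeros we take conjugate values of $\bu_j$ and of $\zeta_j$. At
a real zero $\bu_j$ is either real or purely imaginary, and we take $\zeta_j$ to be
of the same type. Then $\bc$ is real, and the $z_j$ obey the same reality conditions
as the $\zeta_j$.

We have $\|\bc\|\le e^{Cr}\varrho$. By (\ref{zeromode}) and (\ref{hermite}),
\[
M\bF=t\mu\Big(\zeta_0{\bf e}_0+\sum_j\zeta_j{\bf x}_j\Big)+O(\varrho^3)
\qquad\mbox{on }\overline\Omega_1 .
\]
Hence ${\bf y}=O(e^{Cr}\varrho)$ and $\bF^TM\bF=t\mu\zeta_0+O(e^{Cr}\varrho^3)$. Since
$\sigma_j$ and $\bu_j$ move by $O(e^{Cr}\varrho)$, we obtain
\beq
z_j=\zeta_j+O(e^{Cr}\varrho^2),\qquad g_0=t\mu\,\zeta_0+O(e^{Cr}\varrho^2).
\label{approx}
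\eeq
The second estimate holds on $\partial\Omega_1$ by (\ref{simple}), and inside by the
maximum principle. Now put
\[
z_0=\Pi_{K_1}\big(g_0/(t\mu)\big),\qquad g_1=g_0-t\mu\,z_0 .
\]
The product $K_1d$ is of order $r^{7/6}$. So (\ref{hermite}), (\ref{residues}) and
(\ref{approx}) show that
\[
\|z_0-\zeta_0\|=o(\varrho),\qquad\sup_{\Omega_2}|g_1|\le e^{-r^{1.1}}\varrho^2,\qquad
w_j(g_1)=o(\varrho^2).
\]

Consider the system of equations
\beq
z_0=0,\qquad z_j=0\ \ (\sigma_j\mbox{ real}),\qquad
z_j^2+w_j(g_1)=0\ \ (\Im\sigma_j>0).
\label{system}
\eeq
The left-hand sides define a continuous map from a product of balls, intervals and
discs into a real vector space of the same dimension. Compare it with the map whose
components are $\zeta_0$, $\zeta_j$ and $\zeta_j^2$, respectively. At a boundary point
some variable has norm $\varrho$. The corresponding components of the two maps then
differ by a relative amount $o(1)$, so the linear homotopy between the maps does not
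vanish there. The second map has Brouwer degree equal to a power of two. Therefore
(\ref{system}) has a solution, and we let $W_r^-$ be the corresponding real potential
$W_Q$.

For this potential (\ref{partial}) becomes
\[
g=g_1+\sum_j\frac{w_j(g_1)}{\sigma-\sigma_j}.
\]
Choose $r'\in[r,r+1]$ so that the circle $|\sigma|=r'$ stays at distance $r^{-5}$
from the zeros. By (\ref{residues}), $|g|\le e^{-\Phi}$ on the part of this circle
with $\Re\sigma\geq2h$. Since $\det(EM)=E_d\,g\det(E'M')$ and $|E_d|\le e^{Cr}$, the
bound (\ref{upper}) gives (\ref{goal}).

To obtain $W_r^+$, we solve instead the system in which $z_0$ and all the $z_j$ vanish.
The same argument applies. Now $g$ is holomorphic in $\Omega_1$, so by (\ref{factor})
and (\ref{schur}) every $-\sigma_j$ is a zero of $\cD$. By (\ref{square}) and
(\ref{lapU}), the number of these in $|\sigma|\le r$ is at least
\[
\frac{1-o(1)}{2\pi}\int_{\delta r/3<|\sigma|<r,\ \Re\sigma>0}4\Re\sigma
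=\frac{4r^3}{3\pi}\Big(1-\frac{\delta^3}{27}-o(1)\Big)>0.4\,r^3 .
\]
This establishes (\ref{onescale}), and with it (\ref{main}).

\section{Conclusion}
\label{conclusion}

The result of this paper is (\ref{main}). It shows that a non-zero, real, smooth,
compactly supported potential in three dimensions need not satisfy the lower bound
(\ref{conj}), and that $N_V(r)/r^3$ need not converge. Potentials for which both fail
can be found arbitrarily close, in $C^\infty$, to any given one. This is compatible
with the generic results quoted in Section \ref{intro}. They concern either upper
limits, or sets which are large in the sense of pluripotential theory rather than of
category.

The mechanism depends on there being many coupled channels. A thin layer has little
influence on any single entry of the boundary matrix. But the vector $\bF$ combines
$K$ entries of each row, and this is enough to produce the zero mode (\ref{zeromode}).
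Once that mode is present, the determinant responds to extremely small changes of the
potential. The function $\Phi$ describes the response: zeros are taken away where
$\Delta\Phi>0$, and they reappear at higher frequencies, where $\Delta\Phi<0$.

Some questions are not answered here. We have few resonances only along a sparse
sequence of radii, so the weaker assertion that $\limsup N_V(r)/r^3>0$ for every real
$V\ne0$ remains open. The layers we add change sign, and we draw no conclusion about
potentials of one sign or about obstacles. Finally, we expect the construction to
extend to higher odd dimensions, but we have carried it out only in three.

\newpage
\appendix
\numberwithin{equation}{section}

\section{Asymptotic estimates}
\label{appA}

We first record the behaviour of the Bessel functions. For $\ell\le L$,
$\Re z\geq h/2$ and $cr\le|z|\le Cr$,
\beq
f_\ell(z)=\tfrac12(z/\kappa)^{1/2}\exp\big(\kappa-\nu\,{\rm arsinh}(\nu/z)\big)\,(1+o(1))
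\label{lg}
\eeq
uniformly, where now $\kappa^2=z^2+\nu^2$. If $\nu\le r^{1/3}$, both sides equal
$\frac12e^z(1+O(\nu^2/r))$, by the terminating expansion of $f_\ell$. If
$\nu\geq r^{1/3}$, we use the Liouville-Green approximation with Olver's error
bound~\cite[Chapters 6 and 10]{olv} along the segment from $0$ to $z$, on which
$\varphi$ increases. The relative error is controlled by $1/\nu$ and by the variation
of $1/(8\kappa)-5\nu^2/(24\kappa^3)$. On the segment $|\kappa|^2\geq c\nu^2r^{-\theta}$,
so this variation is $O(r^{3\theta/2}/\nu)$.

The error in (\ref{lg}) is holomorphic, and may be differentiated by Cauchy's
inequality on discs of radius $ch$. Hence on $\cR$
\beq
\ln|E_\ell|=2\varphi(\nu,\sigma)+O(\ln r),\qquad
\dot E_\ell/E_\ell=2\kappa/\sigma+O(1/h).
\label{Ebounds}
\eeq
Since $\Re\kappa\geq\Re z$, we also have
\beq
|f_\ell(\sigma\rho)/f_\ell(\sigma)|\le Cr^\theta e^{-(1-\rho)\Re\sigma},\qquad
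1/2\le\rho\le1+1/r .
\label{decay}
\eeq
It follows that the $L^2$ norm of $\phi_i$ on $|x|\le1-b$ is at most
$r^Ce^{-b\Re\sigma}$. To cover $|x|\le1/2$, use
$\chi\phi_i=G_\sigma[-\Delta,\chi]\phi_i$ with a cut-off $\chi$ supported in $|x|\le3/4$.
By interior estimates, the derivatives of $\phi_i$ of order $j\le r$ are at most
$r^{C+3j}$ in the shell $|\rho-1|\le r^{-2}$.

We now prove (\ref{old}). By the last inequality of (\ref{beta}) there is a constant
$c_3>0$ such that, on $\cR$,
\beq
|E_\ell|^{-1}\le te^{-ch}\qquad\mbox{for }\ell\le c_3r .
\label{low}
\eeq
This deals with the soft columns of $E^{-1}$. If $\Re\sigma\geq3h/b$, the decay of the
$\phi_i$ gives $\|T_0\|\le t^2$, which is more than enough.

Suppose then that $\Re\sigma\le3h/b$, and put $\lambda=i\sigma$. By symmetry we may
assume that $\Re\lambda>0$, so that $0<\arg\lambda\le Ch/r$. Expand plane waves in
spherical harmonics. Up to diagonal unitary factors, $|E|^{1/2}T_0|E|^{1/2}$ is then a
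compression of the operator on $L^2(S^2)$ with kernel
\[
\frac\lambda{8\pi^2}\big\langle e^{-i\lambda x\cdot\omega},\cT_{V_0}e^{i\lambda x\cdot\omega'}\big\rangle .
\]
Apart from a factor $O(C^j)$, the $j$th term of its Born series is
\[
\lambda\int\widehat{V_0}(\lambda\omega-\xi_1)\,\widehat{V_0}(\xi_1-\xi_2)\cdots
\widehat{V_0}(\xi_{j-1}-\lambda\omega')\prod_{i<j}\frac{d\xi_i}{\xi_i^2-\lambda^2}.
\]
We deform each radial integration, replacing $\xi$ by
$\zeta(\xi)=e^{i\vartheta(|\xi|)}\xi$. Here $\vartheta$ equals $\arg\lambda-1/|\lambda|$
for $|\xi|\le2|\lambda|$, decreases linearly to zero at $3|\lambda|$, and vanishes beyond.
No pole is crossed, and $|\zeta^2-\lambda^2|\geq|\lambda|$. Furthermore
\[
|\Re(\zeta-\zeta')|\geq\tfrac12|\xi-\xi'|,\qquad
|\Im(\zeta-\zeta')|\le Ch\min(1,|\xi-\xi'|/r)\le Cr^{-\theta/2}|\xi-\xi'|^{1-\theta/2},
\]
and $\lambda\omega=\zeta(|\lambda|\omega)+O(1)$. By (\ref{gevrey}), each factor
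$\widehat{V_0}$ is at most $C(1+|\xi-\xi'|)^{-4}$. A bound of this form is preserved by
convolution, up to a constant. So the $j$th term is at most
$C^jr^{2-j}(1+r|\omega-\omega'|)^{-4}$, and by Schur's test its operator norm is at most
$(C/r)^j$. This proves the first part of (\ref{old}).

If the polynomial factor of $V_0$ has degree at most $p_0$, with $p_0\geq1$, the $j$th
term changes $\ell$ by at most $jp_0$. For soft $k$ we therefore have
\[
|(T_0)_{ik}|\le|E_{\ell_i}E_d|^{-1/2}(C/r)^{\max(1,|\ell_i-d|/p_0)} .
\]
For $\ell_i\le c_3r$ this is $O(te^{-ch})$ by (\ref{low}). For $\ell_i>c_3r$ it is at most
$e^{Cr}r^{-cr}$. The second part of (\ref{old}) follows.

\section{Oscillating potentials}
\label{appB}

In this appendix we construct $W_Q$ and prove (\ref{synth}). Put $k=r^A$ and $D=5Ad$, so
that $\eta=r^{-6D}$ and $\eta^B=r^{-(A-10)D}$. We write $H=-\Delta+\sigma^2$, and $u,v$
stand for any two of the $\phi_i$.

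Let $\chi$ be a fixed bump function of Gevrey class two, evaluated at $r^2(\rho-1)$. It is
supported in $|\rho-1|\le r^{-2}$, and equals one on the inner shell
$|\rho-1|\le r^{-2}/2$. Functions are measured in the submultiplicative norms
\[
|a|_j=\sum_{|\alpha|\le j}\frac{r^{-6|\alpha|}}{\alpha!}\sup|\partial^\alpha a|,\qquad r\le j\le2r .
\]
A differentiation lowers $j$ by one and costs a factor of at most $2r^7$. We start from
$j=\lfloor2r\rfloor$ and use only $O(AD)=o(r)$ derivatives, so we suppress the index.

Give the shell $1\le|y|\le2$ the probability measure which is uniform in $|y|$ and in
direction. Take a cubature formula for it which is exact to degree $2D$, with nodes
$y_\gamma$ and weights $\varpi_\gamma>0$. We use Gauss nodes in $|y|$ and in the cosine of
the polar angle, and $2D+1$ equally spaced azimuths. The points $\pm y_\gamma$ are then at
mutual distance at least $cD^{-2}$. Put $k_\gamma=ky_\gamma/|y_\gamma|^2$, and
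\beq
W=W_{\rm rad}+\sum_\gamma(2\tau\varpi_\gamma)^{1/2}|k_\gamma|\,(\chi+a_\gamma)\cos(k_\gamma\cdot x).
\label{W}
\eeq
The number $\tau$ is defined by
\[
t=\tfrac43m_2\,\tau k^{-2}\int\chi^2d\rho,\qquad m_2=\sum_\gamma\varpi_\gamma|y_\gamma|^2 .
\]
The $a_\gamma$ will be supported in the interior of the inner shell, with $|a_\gamma|\le1$.
The radial potential $W_{\rm rad}$ will be supported in $1-b/2\le\rho\le1+r^{-2}$, and each
of its derivatives will be at most $t$ times a power of $r$. So each derivative of $W$ is at
most $t^{1/2}=e^{-h}$ times a power of $r$, and $W\to0$ in $C^\infty$.

Let $G^0=G_\sigma-G_\sigma\cT_{V_0}G_\sigma$ be the resolvent belonging to $V_0$, and let
$\tilde u=u-G_\sigma\cT_{V_0}u$. The resolvent identity gives
\[
\langle u,(\cT_{V_0+W}-\cT_{V_0})v\rangle=\langle\tilde u,W\tilde v\rangle
-\langle W\tilde u,G^0W\tilde v\rangle+O(r^Ct^{3/2}).
\]
The supports of $V_0$ and $W$ are at least $b/2$ apart. So on the support of $W$, both
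$\tilde u-u$ and $G^0-G_\sigma$ are $O(e^{-ch})$. The functions $\tilde u$ and $\tilde v$
solve the free equation near the shell. Hence the oscillating part of $W$ contributes
$O(e^{-r})$ to the first term, by $\lfloor r\rfloor$ integrations by parts.

In the second term we use the Fourier transform. Up to an error $O(e^{-r})$, the transform
of $(\chi+a_\gamma)v$ is supported in $|\xi|\le r^9$. Only products with opposite wave
vectors therefore survive. For these,
\[
|k_\gamma|^2e^{\mp ik_\gamma\cdot x}G_\sigma e^{\pm ik_\gamma\cdot x}
=\big(1\mp2iy_\gamma\cdot\partial/k+|y_\gamma|^2H/k^2\big)^{-1}.
\]
Let $R_\gamma$ be the even part of the Taylor polynomial of degree $D$, in $y_\gamma$, of
the right-hand side. It is a real polynomial in $\partial/k$ and $\sigma^2/k^2$, with
coefficients at most $C^D$. The Taylor remainder is $O((Cr^9/k)^D)$. The operator $Z$ in
(\ref{M}) has a negligible effect, so up to $O(t\eta^B)$ the contribution of $W$ to $M$ is
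\beq
\langle u,W_{\rm rad}v\rangle-\tau\sum_\gamma\varpi_\gamma
\big\langle(\chi+a_\gamma)u,R_\gamma(\chi+a_\gamma)v\big\rangle .
\label{second}
\eeq
We treat separately the terms without and with the $a_\gamma$.

\begin{itemize}
\item[1.] \emph{The diagonal term.} By exactness of the cubature,
\[
\sum_\gamma\varpi_\gamma R_\gamma=1+\frac{m_2}{k^2}\Big(\frac13H-\frac43\sigma^2\Big)
+\sum_{2\le j\le D/2}k^{-2j}p_j(\Delta,\sigma^2),
\]
where $p_j$ is homogeneous of degree $j$ with coefficients at most $C^j$. So the terms of
(\ref{second}) without $a_\gamma$ are diagonal. We choose $W_{\rm rad}$ to cancel them in
the soft channels.

Let $\Xi_\ell(\rho)=f_\ell(\sigma\rho)^2/f_\ell(\sigma)^2$. It satisfies
$\Xi_\ell'''=4q_\ell\Xi_\ell'+2q_\ell'\Xi_\ell$, where
$q_\ell=\sigma^2+\ell(\ell+1)/\rho^2$ and primes now denote $d/d\rho$. For $w$ vanishing at
large $\rho$, integration by parts over $\rho\geq1/2$ gives, up to boundary terms at
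$\rho=1/2$,
\beq
\sigma^2\!\int w\,\Xi_\ell=\int({\cal K}_\ell w)\,\Xi_\ell,\qquad
{\cal K}_\ell w=\frac{w''}4-\ell(\ell+1)\Big(\frac w{\rho^2}+\frac1{\rho^3}\int_\rho^\infty w\Big).
\label{recursion}
\eeq
This is the familiar recursion operator for squared solutions~\cite{gd}.

In a soft channel we use the radial equation to remove all derivatives of $f_d$ beyond the
first, and integrate by parts once. This expresses the coefficient of $k^{-2j}$ as a sum of
terms $\sigma^{2i}\int w\,\Xi_d$, with $w$ real and independent of $\sigma$. By
(\ref{recursion}), it then becomes $\int W_j\Xi_d$, with $W_j$ real and independent of
$\sigma$. We have used $O(j)$ operations, each costing a fixed power of $r$. So
$|W_j|\le r^{C(j+1)}$ with $C$ absolute, and similarly for its derivatives. Let $W_{\rm rad}$
be $\tau\sum k^{-2j}W_j$, multiplied by a fixed cut-off which equals one for $\rho\geq1-b/4$
and vanishes for $\rho\le1-b/2$. By (\ref{decay}), the cut-off and the boundary terms cause
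errors $O(te^{-ch})$. The soft entries thus cancel to this accuracy.

Now consider a hard channel. The term $j=0$ is $\int\chi^2uv$, and
$\langle\chi u,H\chi v\rangle=\int|\nabla\chi|^2uv$. These two are already potentials. We
take them over unchanged into $W_0$ and $W_1$, so that they cancel in every channel. The terms
with $j\geq2$ contribute $O(t/r)$, since $A$ is large. By (\ref{recursion}), with $w=\chi^2$,
what remains is
\[
\tfrac43m_2\tau k^{-2}\int({\cal K}_\ell w-{\cal K}_dw)\,\Xi_\ell=-t\Lambda_\ell(1+o(1)).
\]
Here we used that $\Xi_\ell=1+o(1)$ on the support of $\chi$, and that
$\int|\Xi_\ell|=o(1)$ by (\ref{decay}). This is the term $t\Theta$ of (\ref{synth}).

\item[2.] \emph{The term $[Q]$.} Consider the operators
$\sum_{|\alpha|\le D}b_\alpha(\partial/k)^\alpha$ which are equal to their transposes and
whose coefficients are supported in the interior of the inner shell. We give them the norm
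$\max|b_\alpha|$. The remaining terms of (\ref{second}) are
$\tau\langle u,({\cal B}_1(a)+{\cal B}_2(a))v\rangle$, where ${\cal B}_1$ and ${\cal B}_2$ are
operators of this kind, linear and quadratic in $a=(a_\gamma)$.

In ${\cal B}_2$ we have replaced $\sigma^2$ by $\Delta$ acting on $v$, and symmetrised. It is a
quadratic map of norm at most $C^D$. Since $\chi=1$ near the support of $a_\gamma$, and
$Hu=Hv=0$, the linear term is
\[
{\cal B}_1(a)=-\sum_\gamma\varpi_\gamma\sum_{j\le D/2}(-4)^j
\big\{a_\gamma,(y_\gamma\cdot\partial/k)^{2j}\big\},
\]
where the braces denote the anticommutator.

The map ${\cal B}_1$ has a real right inverse ${\cal S}$ of norm at most $C^D$. Indeed, an
operator equal to its transpose has even order. By repeatedly subtracting the leading part,
it can be written as $\sum\{b_\alpha,(\partial/k)^\alpha\}$ with $|\alpha|$ even. Each
derivative falling on a coefficient brings a factor $O(Dr^7/k)$, so the new coefficients are
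controlled by the old ones. Next, let $\pi_\alpha(y)$ be the polynomials of degree at most $D$
which are dual to the monomials $y^\alpha$ with respect to our measure. They are bounded by
$C^D$ on the shell, and the duality also holds for the cubature. Taking $a_\gamma$ to be a
suitable multiple of $\pi_\alpha(y_\gamma)b_\alpha$, with a factor of modulus at most one,
produces exactly $\{b_\alpha,(\partial/k)^\alpha\}$.

To turn a boundary form into such an operator, we replace the evaluation at $\rho=1$ by
integration against
\[
\psi(\rho)=\sum_{j=1}^{AD}(-1)^{j-1}\binom{AD}j\frac{r^3}j\,\psi_0\big(r^3(\rho-1)/j\big).
\]
Here $\psi_0$ is a fixed Gevrey bump of class two and integral one, and the $q_{\alpha\alpha'}$
are extended to be independent of $\rho$. The error is a finite difference of order $AD$ with
step $O(r^{-3})$. It is at most $r^{-AD}$ for $\|Q\|\le\eta$, since the derivatives of order
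$j=O(AD)$ of $u$ and $v$ are at most $r^C(Crj)^j$. Integrating by parts and multiplying by
$t/\tau$, we obtain an operator $\tilde Q$ of norm at most $r^{2D}\|Q\|\le r^{-4D}$. We have
used $k^{5d}=r^D$.

Finally, start from $a=0$ and apply the iteration
\[
a\mapsto{\cal S}\big(\tilde Q-{\cal B}_2(a)\big)
\]
$A$ times. The iterates have norm at most $r^{-3D}$, and each step reduces the residual
${\cal B}_1(a)+{\cal B}_2(a)-\tilde Q$ by a factor of at least $r^D$. The final residual
contributes $O(t\eta^B)$ to $M$. The resulting $a$ is polynomial in $Q$, and real for real
$Q$. With this choice (\ref{W}) is the required potential $W_Q$.
\end{itemize}

\section{Splitting of multiple zeros}
\label{appC}

Here we find the form $Q_1$ for which (\ref{nd}) holds. Let $\omega_\alpha$ be the $O(r^2)$
nodes of a cubature formula on $S^2$ which has positive weights and is exact to degree $2L$.
Take
\[
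Q_1(u,v)=\sum_\alpha x_\alpha(\sigma)\,(\Lambda u)(\omega_\alpha)\,(\Lambda v)(\omega_\alpha),\qquad
x_\alpha(\sigma)=\eta^2\sum_{j=0}^3\xi_{\alpha j}(\sigma/r)^{2j},
\]
where the $\xi_{\alpha j}$ are independent and uniformly distributed on $[-1,1]$. On the
$\phi_i$ this agrees with a real boundary form of norm at most $r^C\eta^2$. One replaces
$\sigma^2$ by $\Delta$, and evaluation at $\omega_\alpha$ by integration against the
reproducing kernel of degree $2L$. The soft columns vanish because of the factors $\Lambda$.

Fix $\sigma\in\Omega_0$. The random part of $\hat M_*$ is
$\sum x_\alpha{\bf b}_\alpha{\bf b}_\alpha^T$, where ${\bf b}_\alpha$ has the entries
$t^{1/2}\Lambda_{\ell_i}Y_i(\omega_\alpha)/n_i$. Up to an error of norm $o(1)$, $\hat M_*$ is
diagonal, and its entries have modulus at least $3/4$ in the channels where
$t|\Lambda_\ell E_\ell|\le1/10$. So a vector with $|\hat M_*v|\le|v|/10$ has at least half of
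its norm in the other channels. In those channels $t^{1/2}|\Lambda_{\ell_i}|/n_i\geq c$. By the
cubature formula, a weighted mean of the $|{\bf b}_\alpha^Tv|^2$ is then at least $c|v|^2$.

Let $\epsilon$ be small, and consider the event that the left-hand side of (\ref{nd}) is at most
$\epsilon$ for some unit vector $v$. Put $\iota=1$ if $\sigma$ is real and $\iota=2$ otherwise.
The pair $(x_\alpha,\dot x_\alpha)$ takes values in the unit ball of $\mathbb R^{2\iota}$. By
Hermite interpolation at $\sigma^2$ and $\bar\sigma^2$, it has a density bounded by
$\Gamma=\eta^{-5}$ in the first case, and by $\Gamma=\eta^{-9}|\Im\sigma|^{-4}$ in the second.
There are two possibilities.

\begin{itemize}
\item[(i)] Two singular values of $\hat M_*$ are at most $\epsilon^{2/3}$. By the remark above
and the Cauchy-Binet formula, there are indices $\alpha\ne\alpha'$ and a matrix $V$ with two
columns such that
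\[
({\bf b}_\alpha,{\bf b}_{\alpha'})^TV=I_2,\qquad\|V\|\le r^C,\qquad\|\hat M_*V\|\le r^C\epsilon^{2/3}.
\]
Fix these indices and the variables at all the other nodes. Suppose that two values of
$(x_\alpha,x_{\alpha'})$ have this property, with matrices $\hat M_1,V_1$ and $\hat M_2,V_2$. Then
$V_2^T(\hat M_1-\hat M_2)V_1$ is the diagonal matrix formed from the differences of the two
values. It is $O(r^C\epsilon^{2/3})$, because $\hat M_2$ is symmetric. So the possible values
form a set of diameter at most $r^C\epsilon^{2/3}$. Summing over the indices, the probability is
at most $r^C\Gamma^2\epsilon^{4\iota/3}$.

\item[(ii)] Only one singular value is that small. It is then at most $\epsilon$, and up to a
phase $v$ lies within $C\epsilon^{1/3}$ of the corresponding singular vector $v_1$. Hence
$|v_1^T\hat{\dot M}_*v_1|\le C\epsilon^{1/3}$. For some $\alpha$ we have
$|{\bf b}_\alpha^Tv_1|\geq c$. Fix $\alpha$ and the variables at all the other nodes. The
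argument of (i) confines $x_\alpha$ to a set of diameter $C\epsilon$. Once $x_\alpha$ is given,
$v_1$ is determined up to a phase, and $v_1^T\hat{\dot M}_*v_1$ is an affine function of
$\dot x_\alpha$ with slope $({\bf b}_\alpha^Tv_1)^2$. So $\dot x_\alpha$ is confined to a set of
diameter $C\epsilon^{1/3}$. The probability is at most $r^C\Gamma\epsilon^{4\iota/3}$.
\end{itemize}

The minimum over $v$ of the left-hand side of (\ref{nd}) is a Lipschitz function of $\sigma$,
with a constant independent of $r$. It is therefore enough to test it on a net of mesh
$c\epsilon$, which has at most $r^C\epsilon^{-\iota}$ points. On the real axis we take
$\epsilon=\eta^{33}$. The probability of failure is then at most $r^C\eta$, and success also
covers the strip $|\Im\sigma|\le\eta^{34}$. Outside this strip $\Gamma\le\eta^{-145}$, and we take
$\epsilon=\eta^{440}$. The probability of failure is at most $r^C\eta^3$. Both probabilities tend
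to zero, so some choice of the $\xi_{\alpha j}$ gives (\ref{nd}).

\begin{thebibliography}{99}

\bibitem{km} K. Kirsten and A. J. McKane, Functional determinants for general Sturm-Liouville problems, J. Phys. A {\bf 37} (2004) 4649.

\bibitem{dz} S. Dyatlov and M. Zworski, {\it Mathematical Theory of Scattering Resonances} (AMS, Providence, 2019).

\bibitem{zw17} M. Zworski, Mathematical study of scattering resonances, Bull. Math. Sci. {\bf 7} (2017) 1.

\bibitem{zw87} M. Zworski, Distribution of poles for scattering on the real line, J. Funct. Anal. {\bf 73} (1987) 277.

\bibitem{zw89a} M. Zworski, Sharp polynomial bounds on the number of scattering poles, Duke Math. J. {\bf 59} (1989) 311.

\bibitem{zw89b} M. Zworski, Sharp polynomial bounds on the number of scattering poles of radial potentials, J. Funct. Anal. {\bf 82} (1989) 370.

\bibitem{ste} P. Stefanov, Sharp upper bounds on the number of the scattering poles, J. Funct. Anal. {\bf 231} (2006) 111.

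\bibitem{sz} H. F. Smith and M. Zworski, Heat traces and existence of scattering resonances for bounded potentials, Ann. Inst. Fourier {\bf 66} (2016) 455.

\bibitem{sab} A. S\'a Barreto, Remarks on the distribution of resonances in odd dimensional Euclidean scattering, Asymptot. Anal. {\bf 27} (2001) 161.

\bibitem{lp} P. D. Lax and R. S. Phillips, Decaying modes for the wave equation in the exterior of an obstacle, Comm. Pure Appl. Math. {\bf 22} (1969) 737.

\bibitem{vas} A. Vasy, Scattering poles for negative potentials, Comm. Partial Differential Equations {\bf 22} (1997) 185.

\bibitem{chr} T. Christiansen, Schr\"odinger operators with complex-valued potentials and no resonances, Duke Math. J. {\bf 133} (2006) 313.

\bibitem{dv} T.-C. Dinh and D.-V. Vu, Asymptotic number of scattering resonances for generic Schr\"odinger operators, Comm. Math. Phys. {\bf 326} (2014) 185.

\bibitem{ch} T. Christiansen and P. D. Hislop, The resonance counting function for Schr\"odinger operators with generic potentials, Math. Res. Lett. {\bf 12} (2005) 821.

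\bibitem{cun} T. Cunningham, Schr\"odinger operators with generic potentials achieve maximal resonance density, arXiv:2606.09358.

\bibitem{dvw} V. Duch\^ene, I. Vuki\'cevi\'c and M. I. Weinstein, Scattering and localization properties of highly oscillatory potentials, Comm. Pure Appl. Math. {\bf 67} (2014) 83.

\bibitem{dro} A. Drouot, Scattering resonances for highly oscillatory potentials, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 51} (2018) 865.

\bibitem{nash} J. Nash, $C^1$ isometric imbeddings, Ann. Math. {\bf 60} (1954) 383.

\bibitem{won} W. M. Wonham, On pole assignment in multi-input controllable linear systems, IEEE Trans. Automat. Control {\bf 12} (1967) 660.

\bibitem{weg} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B {\bf 44} (1981) 9.

\bibitem{min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, Comm. Math. Phys. {\bf 177} (1996) 709.

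\bibitem{yul} R. S. Yulmukhametov, Approximation of subharmonic functions, Anal. Math. {\bf 11} (1985) 257.

\bibitem{ik} H. Isozaki and E. Korotyaev, New trace formulas in terms of resonances for three-dimensional Schr\"odinger operators, Russ. J. Math. Phys. {\bf 25} (2018) 27.

\bibitem{wal} J. L. Walsh, {\it Interpolation and Approximation by Rational Functions in the Complex Domain} (AMS, Providence, 1969).

\bibitem{olv} F. W. J. Olver, {\it Asymptotics and Special Functions} (A K Peters, Wellesley, 1997).

\bibitem{gd} I. M. Gel'fand and L. A. Dikii, Asymptotic behaviour of the resolvent of Sturm-Liouville equations and the algebra of the Korteweg-de Vries equations, Russian Math. Surveys {\bf 30}, no.~5 (1975) 77.

\end{thebibliography}

\end{document}
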